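\documentclass[12pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem*{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\title{On the Multiplicity of the First Eigenvalue of a Surface}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract} We prove that the multiplicity of the first
positive eigenvalue of the Laplacian on a closed orientable surface
of genus $g$ is $o(g)$, uniformly over all Riemannian metrics. The
proof rests on a finite dimensional theorem, which also disproves
the conjecture of Kotlov, Lov\'asz and Vempala on the Colin de
Verdi\`ere number of a graph and its complement.
\end{abstract}

\section{Introduction}

This paper, like Agrachev's study \cite{Ag} of self-adjoint
operators with multiple ground states, uses rank one deformations.
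We apply them to an old question of spectral geometry.

Let $m(g)$ be the largest multiplicity of the first positive
eigenvalue of the Laplacian, over all smooth metrics on a closed
connected orientable surface of genus $g$. Cheng \cite{Ch} showed
that $m(g)$ is finite. Linear bounds are due to Besson \cite{Be},
Nadirashvili \cite{Na} and S\'evennec \cite{Se}; the last one is
$m(g)\le 2g+3$. The known examples have multiplicity of order at
most $\sqrt g$ (see \cite{CC}), and Colin de Verdi\`ere \cite{Co}
conjectured an exact value of this order. His formula fails in
genus 10 and 17 \cite{FGPP}, but this says nothing about the rate
of growth.

Sublinear bounds have been obtained under geometric assumptions.
Letrouit and Machado \cite{LM} proved the bound $O(g/\log\log g)$
for pinched negative curvature and injectivity radius bounded from
below. He, Wu and Zhang \cite{HWZ} treated hyperbolic surfaces with
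$o(g)$ short closed geodesics. To our knowledge, no sublinear bound
was available even for the class of all hyperbolic surfaces. Our
main result, Theorem~2, states that $m(g)/g\to0$. We give no rate,
and we do not decide whether $m(g)=O(\sqrt g)$.

Agrachev filters self-adjoint operators by the multiplicity of the
ground state. His description of this filtration
\cite[Lemma~1]{Ag} comes from the rank one deformation
$A\mapsto A-t\,e^*\otimes e$, which changes the multiplicity by at
most one, combined with a map that moves the eigenvalues and keeps
the eigenvectors. He uses one vector $e$ to contract a space of
operators. We use many nonnegative vectors $e$ to take a single
operator apart. After $O(g)$ such deformations of a resolvent, the
eigenvalue in question lies above the spectrum, while the operator
still preserves positivity. The way back is recorded by a symmetric
matrix of size $O(g)$, whose off-diagonal entries are nonpositive
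and whose kernel has exactly the dimension we want to estimate. The
cohomological calculations of \cite{Ag} are not needed for this.

Theorem~1 bounds the kernel of such a matrix. It assumes that there
is at most one negative eigenvalue and that the indices can be
coloured so that any $2L$ colours span a positive definite
submatrix. Nothing is assumed about the sizes of the entries. This
is why short geodesics do no harm.

The simplest case is that of an $n\times n$ matrix with no negative
eigenvalue. By the Perron--Frobenius theorem, each irreducible
block contributes at most one dimension to the kernel. A singular
block has more than $2L$ indices, so the kernel has dimension less
than $n/2L$. One negative eigenvalue destroys this argument, since
the matrix may well be irreducible. Theorem~1 says that a similar
estimate survives for large $n$.

The same theorem applies to the Colin de Verdi\`ere number $\mu(G)$
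of a graph \cite{Co1}. Kotlov, Lov\'asz and Vempala \cite{KLV}
conjectured that $\mu(G)+\mu(\overline G)\ge n-2$ for every graph
on $n$ vertices, where $\overline G$ is the complement. Corollary~1
shows that this sum can be an arbitrarily small fraction of $n$.

Several ingredients are borrowed. The comparison of traces after
the removal of a sparse set of indices is due to Jiang, Tidor, Yao,
Zhang and Zhao \cite{JTYZZ}, and it also underlies \cite{LM}. We
use the version with random removal and supports of closed walks,
due to McKenzie, Rasmussen and Srivastava \cite{MRS}. Subtraction
of a rank one part from a positive kernel is Nummelin's splitting
\cite{Nu}. The graphs in Corollary~1 are blow-ups of random graphs,
which are known to have small clique minors (see \cite{Fo}). The
new steps are the choice of scale in Theorem~1 and the exact
reduction of a surface to a matrix.

Section~2 collects elementary facts. Theorems 1 and 2 are stated
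and proved in Section~3. The two results from the literature that
we need on surfaces are recalled in the appendices.

\smallskip
All Hilbert spaces are real, and $e^*\otimes e$ is the operator
$x\mapsto\langle x,e\rangle e$. Inequalities between vectors or
matrices are understood entrywise. If $M$ is a matrix and $S$ is a
set of indices, then $M_S$ is the principal submatrix on $S$ and
$S^c$ is the complement of $S$.

\section{Preliminaries}

We begin with the effect of several rank one deformations.

\begin{prop} Let $P$ be a bounded, invertible, positive definite
operator on a Hilbert space, let $e_1,\ldots,e_n$ be vectors, and
let $M_{ij}=\delta_{ij}-\langle P^{-1}e_i,e_j\rangle$. For any
$S\subset\{1,\ldots,n\}$, the operator
$P-\sum_{i\in S}e_i^*\otimes e_i$ and the matrix $M_S$ have kernels
of the same dimension and the same number of negative eigenvalues.
\end{prop}
{\bf Proof.} Set $V\xi=P^{-1/2}\sum_{i\in S}\xi_ie_i$ for
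$\xi\in\mathbb R^S$. The operator is congruent to $I-VV^*$, and
$M_S=I-V^*V$. The nonzero eigenvalues of $VV^*$ and $V^*V$ agree,
with multiplicities. \qquad $\square$

\medskip
Removal of one index from a symmetric matrix lowers the
multiplicity of any eigenvalue by at most one. It does not increase
the number of negative eigenvalues.

A real symmetric matrix with nonpositive off-diagonal entries will
be called a {\it Schr\"odinger matrix}. Such a matrix $N$ satisfies
$\langle N|f|,|f|\rangle\le\langle Nf,f\rangle$. The next facts are
standard.

\begin{prop} Let $N$ be a positive definite Schr\"odinger matrix
and $G=N^{-1}$.

{\rm(a)} $G\ge0$.

{\rm(b)} Any Schr\"odinger matrix $N'\ge N$ is positive definite,
and $N'^{-1}\le G$. In particular, $(N_S)^{-1}\le G_S$.

{\rm(c)} Let $e$ be the $i$th coordinate vector and $a\ge0$. The
$i$th row of $(N+a\,e^*\otimes e)^{-1}$ equals the $i$th row of $G$
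divided by $1+aG_{ii}$.

{\rm(d)} $|N_{ij}|\le G_{ij}/(G_{ii}G_{jj}-G_{ij}^2)$ for $i\ne j$.
\end{prop}
{\bf Proof.} For $s>\|N\|$ the matrix $I-N/s$ is nonnegative and
has norm less than 1, so the Neumann series gives (a). Further,
$\langle N'f,f\rangle\ge\langle N'|f|,|f|\rangle\ge\langle
N|f|,|f|\rangle$ and $G-N'^{-1}=G(N'-N)N'^{-1}$. This proves (b);
for its last assertion take $N'=N_S\oplus N_{S^c}$. The same
identity with $N'=N+a\,e^*\otimes e$ gives (c). Finally, in Schur's
formula
$$
(G_S)^{-1}=N_S-N_{S,S^c}(N_{S^c})^{-1}N_{S^c,S} \eqno (1)
$$
the subtracted matrix is nonnegative. For $S=\{i,j\}$ we get (d).
\qquad $\square$

\medskip
Now let $(\Sigma,h)$ be a closed connected surface and $\lambda$
the first positive eigenvalue of its Laplacian. We set
$$
Q(u)=\int_\Sigma\left(|\nabla u|^2-\lambda u^2\right)dA_h,\quad
u\in H^1(\Sigma).
$$
This form has negative index 1, and its kernel is the eigenspace of
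$\lambda$. We call a compact set $F\subset\Sigma$ {\it stable} if
$Q(u)>0$ for every nonzero $u$ that vanishes outside $F$. All
sufficiently small discs are stable. So are compact subsets of
stable sets and finite disjoint unions of stable sets.

\begin{prop} Of two disjoint compact subsets of $\Sigma$, at least
one is stable.
\end{prop}
{\bf Proof.} Otherwise there are two nonzero functions with
disjoint supports and with $Q\le0$. A nontrivial linear combination
$w$ of them has mean value zero and satisfies $Q(w)\le0$. Hence $w$
is an eigenfunction. But $w$ vanishes on a nonempty open set,
contrary to unique continuation. \qquad $\square$

\medskip
If finitely many Lipschitz functions satisfy $\sum\chi_a^2=1$, then
a direct calculation gives the localization formula
$$
Q(u)=\sum_aQ(\chi_au)-\int_\Sigma u^2\sum_a|\nabla\chi_a|^2\,dA.
\eqno (2)
$$
The last integral is conformally invariant, so it may be computed
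in any metric conformal to $h$.

\section{Main Results}

\begin{theorem} Let $0<\varepsilon<1$, and let $L$ be an integer
such that $(1-\varepsilon/4)^L\le\varepsilon/8$. For every $t$
there is a number $n_0$ with the following property. Let $M$ be an
$n\times n$ Schr\"odinger matrix with at most one negative
eigenvalue. Suppose that its indices are coloured with $t$ colours
and that $M_S$ is positive definite whenever $S$ has at most $2L$
colours. Then
$$
\dim\ker M\le\varepsilon n+n_0.
$$
\end{theorem}
{\bf Proof.} Suppose that this fails for some $t$. Then there is a
sequence of such matrices with $n\to\infty$ and
$\dim\ker M\ge\varepsilon n$. We omit the index of the sequence,
and $o(1)$ refers to the limit along it.

Consider partitions of $\{1,\ldots,n\}$ into blocks of at most $L$
elements, and write $E(i)$ for the block containing $i$. Fix a
partition that maximizes
$$
\Phi=\prod_{i=1}^n\left((M_{E(i)})^{-1}\right)_{ii}.
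$$
Multiplication of $M$ on both sides by the same positive diagonal
matrix preserves our assumptions. It multiplies $\Phi$ by a number
that does not depend on the partition. So we may assume that
$$
\left((M_{E(i)})^{-1}\right)_{ii}=\Lambda\doteq2^{t+1},\quad
i=1,\ldots,n. \eqno (3)
$$
We are going to find a partition with a larger value of $\Phi$.

\begin{lemma} The matrix $M+\frac12I$ is positive definite.
\end{lemma}
{\bf Proof.} Write $M=N-W$, where $N$ is the direct sum of the
matrices $M_E$ over the blocks; then $W\ge0$. The {\it type} of a
block is the set of its colours, so there are at most $2^t$ types.
Given a vector $f\ge0$, let $f_a$ be its restriction to the blocks
of type $a$. Two types involve at most $2L$ colours. Therefore
$\langle Mf_a,f_a\rangle\ge0$ and
$\langle M(f_a+f_b),f_a+f_b\rangle\ge0$, which gives
$$
2\langle Wf_a,f_b\rangle\le\langle Nf_a,f_a\rangle+\langle
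Nf_b,f_b\rangle
$$
both for $a=b$ and for $a\ne b$. Summing over $a$ and $b$, we get
$\langle Wf,f\rangle\le2^t\langle Nf,f\rangle$. Take for $f$ a
Perron vector of the nonnegative matrix $N^{-1}W$. We see that the
spectral radius of this matrix is at most $2^t$.

Proposition~2\,(b),(c), applied to each row in turn, and (3) give
$$
\left(N+\tfrac12I\right)^{-1}\le(1+2^t)^{-1}N^{-1}.
$$
Hence $(N+\frac12I)^{-1}W$ has spectral radius less than 1, and
$N+\frac12I-W$ is positive definite. \qquad $\square$

\medskip
We now move the eigenvalues, keeping the eigenvectors, and set
$K=(I+M)^{-1}$. This matrix is nonnegative and positive definite.
Its largest eigenvalue is less than 2 and all the others are at
most 1. The eigenvalue 1 has multiplicity at least $\varepsilon n$.

If $E$ is a block, then $\|M_E^{-1}\|\le L\Lambda$ by (3). So
$(I+M_E)^{-1}-(1+L\Lambda)^{-1}M_E^{-1}$ is positive semidefinite,
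and Proposition~2\,(b) yields
$$
K_{ii}\ge\frac\Lambda{1+L\Lambda}\ge\frac1{L+1},\quad
i=1,\ldots,n. \eqno (4)
$$

\begin{lemma} There are unit vectors $f\ge0$ with at most $L$
nonzero coordinates such that $\|Kf-f\|=o(1)$.
\end{lemma}
{\bf Proof.} Let $\varphi$ be a unit eigenvector for the largest
eigenvalue of $K$. Let $Z_0$ consist of the indices $i$ such that
$$
\varphi_i^2>\frac8{\varepsilon n}\qquad\mbox{or}\qquad
\sum_jK_{ij}>\frac{16}\varepsilon.
$$
The sum of all entries of $K$ is at most $2n$, so
$|Z_0|\le\varepsilon n/4$. Let $\theta$ be the maximum of $\|K_D\|$
over the sets $D\subset Z_0^c$ with $|D|\le L$. We claim that
$\liminf\theta\ge1$.

Fix $k\ge L$ and let $n\ge2^k$. Enlarge $Z_0$ to a random set $Z$
by adding each other index independently with probability
$\varepsilon/4$. The positive definite matrix $K_{Z^c}$ has the
eigenvalue 1 with multiplicity at least $\varepsilon n-|Z|$. Hence
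the expectation of $\mathrm{tr}\,(K_{Z^c})^k$ is at least
$\varepsilon n/2$.

The {\it weight} of a closed walk $i_0,i_1,\ldots,i_k=i_0$ is
$K_{i_0i_1}\cdots K_{i_{k-1}i_k}$. The above expectation is the sum
of the weights of the closed walks avoiding $Z_0$, where a walk
through $l$ distinct indices is counted with the factor
$(1-\varepsilon/4)^l$. The total weight of all closed walks is
$\mathrm{tr}\,K^k\le n+2^k\le2n$. By the choice of $L$, the walks
with $l>L$ contribute at most $\varepsilon n/4$. So the closed
walks avoiding $Z_0$ with $l\le L$ have total weight at least
$\varepsilon n/4$.

On the other hand, such a walk has $j=l-1<L$ steps that enter a new
index, and their times can be chosen in at most $k^j$ ways. The
other steps form $j+1$ segments, each lying in the set of indices
visited so far. For a segment of length $s$ with given ends, the
sum of the weights is at most $\theta^s$. Each of the first $j$
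segments has at most $L$ possible endpoints, and the sum over the
following step is at most $16/\varepsilon$. The last segment ends
at $i_0$. Summing also over $i_0$, we obtain
$$
\frac{\varepsilon n}4\le
n\sum_{j=0}^{L-1}\left(\frac{16kL}\varepsilon\right)^j\theta^{k-j}.
$$
If $\liminf\theta<1$, this is false for a large $k$. The claim is
proved.

Let $f\ge0$ be a unit Perron vector of a matrix $K_D$ of norm
$\theta$, extended by zero. Then $\langle(I-K)f,f\rangle\le o(1)$
and $\langle f,\varphi\rangle^2\le8L/(\varepsilon n)=o(1)$. Let
$f'$ be the projection of $f$ to $\varphi^\perp$. The eigenvalues
of $I-K$ on $\varphi^\perp$ lie in $[0,1]$, so
$\|(I-K)f'\|^2\le\langle(I-K)f',f'\rangle\le o(1)$. It remains to
note that $\|f-f'\|=o(1)$. \qquad $\square$

\medskip
Pass to a subsequence along which the $L$ largest coordinates of
$f$, taken in decreasing order, converge. Replace by zero those
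that tend to zero, and let $D$ be the support of the new vector
$f$. We still have $\|Kf-f\|=o(1)$, and now $f_i\ge a$ on $D$ for a
fixed $a>0$. It follows that $\|K_D\|\ge1-o(1)$ and
$$
\sum_{j\notin D}K_{ij}^2\le a^{-2}\sum_{j\notin D}(Kf)_j^2=o(1),
\quad i\in D.
$$
Apply Proposition~2\,(d) to $I+M$ and use (4). For large $n$ we get
$|M_{ij}|\le2(L+1)^2K_{ij}$ for all $i\in D$ and $j\notin D$. Hence
$$
\|M_{D,D^c}\|=o(1). \eqno (5)
$$
By Lemma~1, $\|(I+M_{D^c})^{-1}\|\le2$. Formula (1) for $I+M$ now
gives $I+M_D=(K_D)^{-1}+o(1)$. The matrix $M_D$ is positive
definite because $|D|\le L$, so its least eigenvalue tends to zero.
Thus the largest diagonal entry of $(M_D)^{-1}$ tends to infinity.

Consider the partition formed by $D$ and the nonempty sets
$E\setminus D$, where $E$ runs over the old blocks. For an old
block $E$ that meets $D$, set $N'=M_{E\cap D}\oplus M_{E\setminus
D}$. We have
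$$
M_E^{-1}-N'^{-1}=M_E^{-1}(N'-M_E)N'^{-1}.
$$
The entries of both inverses lie in $[0,\Lambda]$, by (3) and
Proposition~2\,(b). Moreover, $N'-M_E=o(1)$ by (5). Hence the
diagonal entries of $N'^{-1}$ are $\Lambda-o(1)$. Passage from
$E\cap D$ to $D$ can only increase them, again by
Proposition~2\,(b).

So at most $L^2$ factors of $\Phi$ have changed. Each of them was
equal to $\Lambda$ and is now at least $\Lambda-o(1)$, and the
largest tends to infinity. This contradicts the maximality of
$\Phi$. \qquad $\square$

\medskip
Recall that $\mu(G)$ is the largest corank of a symmetric matrix
$M$, indexed by the vertices of $G$, with the following properties:
$M_{ij}<0$ for adjacent vertices, $M_{ij}=0$ for distinct
nonadjacent ones, $M$ has exactly one negative eigenvalue, and $M$
satisfies Arnold's transversality condition. The last property will
not be used.

\begin{corollary} For every $\delta>0$ there are graphs $G$ with an
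arbitrarily large number $n$ of vertices such that
$\mu(G)+\mu(\overline G)\le\delta n$.
\end{corollary}
{\bf Proof.} We may assume that $\delta<1$. Set
$\varepsilon=\delta/6$, take $L$ from Theorem~1, and put $l=2L+1$.
Two disjoint sets of vertices are called adjacent if an edge joins
them. For large $t$ and $q=\lceil\sqrt t\,\rceil$ there is a graph
$F$ on $t$ vertices such that, in both $F$ and $\overline F$, all
degrees are at least $t/3$ and there are no $q$ disjoint, pairwise
adjacent sets of size at most $l$. Indeed, a uniformly random graph
satisfies the first condition with probability tending to 1. It
violates the second with probability at most
$2(t+1)^{lq}(1-2^{-l^2})^{q(q-1)/2}$, which tends to zero. Fix $t$
so large that also $lq\le\varepsilon t$ and $lq+l<t/3$.

Replace each vertex of $F$ by an independent set of $s$ vertices,
called a colour, and each edge by a complete bipartite graph. Let
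$G$ be the resulting graph on $n=st$ vertices, and let $M$ be a
matrix realizing $\mu(G)$.

Call a set of at most $l$ colours {\it negative} if the
corresponding submatrix of $M$ has a negative eigenvalue. Two
disjoint negative sets are adjacent in $F$, since otherwise $M$
would have two negative eigenvalues. Let $X$ be the union of a
maximal disjoint family of negative sets. Then $|X|\le lq$, and $X$
meets every negative set.

Let $S$ be a set of at most $2L$ colours outside $X$, and suppose
that its submatrix is not positive definite. Then
$\langle Mf,f\rangle\le0$ for a nonzero $f\ge0$ supported on these
colours. Choose $i$ with $f_i>0$, and a neighbour $j$ of $i$ whose
colour is not in $X\cup S$. We have $(Mf)_j\le M_{ij}f_i<0$. Giving
$f$ a small positive $j$th coordinate therefore makes the quadratic
form negative. We have found a negative set disjoint from $X$,
which is impossible.

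Thus Theorem~1 applies after the colours in $X$ are removed, and
$\mu(G)\le2\varepsilon n+n_0\le3\varepsilon n$ for large $s$. Edges
inside a colour played no role in the argument, so the same
estimate holds for $\overline G$. \qquad $\square$

\medskip
One of the graphs $G,\overline G$ has at least $n(n-1)/4$ edges.
Hence the number of edges of a graph is not bounded by any constant
multiple of $\mu n$. In particular, the bound
$\mu n-\binom{\mu+1}2$ conjectured in \cite{Mc} is false.

\begin{theorem} For every $\delta>0$ there is a constant
$C_\delta$ such that, for any smooth Riemannian metric on a closed
connected orientable surface of genus $g\ge2$, the first positive
eigenvalue of the Laplacian has multiplicity at most
$\delta g+C_\delta$. In other words, $m(g)/g\to0$.
\end{theorem}
{\bf Proof.} Let $(\Sigma,h)$ be the surface, $m$ the multiplicity,
and $Q$ the form defined in Section~2. From now on, distances,
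discs, areas, gradients and the injectivity radius refer to the
hyperbolic metric conformal to $h$. The letter $C$ denotes absolute
constants. The thick part and the thin cylinders are described in
Appendix~B.

Set $\iota=\min(\mathrm{inj},1)$. For $0<s_0\le1$ consider the
$\frac1{20}$-Lipschitz function
$\rho=\frac1{20}\min(\iota,s_0)$. Given a compact set $X$, choose a
maximal collection $x_1,\ldots,x_\nu\in X$ such that the discs
$B(x_j,\rho(x_j)/10)$ are disjoint. Then the open discs
$B(x_j,\rho(x_j)/4)$ cover $X$. Let $Y$ be the complement of their
union in $\Sigma$.

\begin{lemma} One can choose $s_0$ and $X$ so that $Y$ and all the
discs $\overline B(x,\rho(x))$ are stable and one of the following
holds:

{\rm(i)} $\nu\le C$;

{\rm(ii)} $s_0=1$, the set $X$ is the thick part, $\nu\le Cg$, and
the closures of all thin cylinders are stable.
\end{lemma}
{\bf Proof.} There are three cases.

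\medskip\noindent
{\bf 1.} Some disc $\overline B(x,s)$ with $s\le\iota(x)/10$ is not
stable. Let $s_0>0$ be the infimum of the radii of such discs, and
let $X$ be such a disc of radius $s<2s_0$. All discs
$\overline B(y,\rho(y))$ are stable by the definition of $s_0$. On
$X$ we have $\iota\ge9s$, so $\rho=s_0/20\ge s/40$ there. Hence
$\nu\le C$. The set $Y$ is disjoint from $X$, so it is stable by
Proposition~3.

\medskip
In the remaining cases we set $s_0=1$, and all discs
$\overline B(x,\rho(x))$ are stable.

\medskip\noindent
{\bf 2.} The closure of some thin cylinder is not stable. Write it
as $T[-w,w]$, where $T[a,b]$ is the part on which the signed
distance to the core geodesic lies in $[a,b]$. Let $a$ be the
supremum of those $b\le w$ for which $T[-w,b]$ is stable. Let $X$
be the union of the circles at levels $-w$ and $a$. On each of them
$\rho$ is constant and the length is at most $60\rho$, so
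$\nu\le C$.

The set $Y$ splits into two disjoint compact parts. One lies in
$T[-w,b]$ for some $b<a$ and is stable. The other is at a positive
distance from $T[-w,a]$. It is therefore disjoint from some
$T[-w,b]$ that is not stable, and so it is stable by Proposition~3.

\medskip\noindent
{\bf 3.} The closures of all thin cylinders are stable. Let $X$ be
the thick part. Then $\rho\ge1/40$ on $X$, and $\nu\le Cg$ because
$\Sigma$ has area $4\pi(g-1)$. The set $Y$ is a disjoint union of
compact subsets of thin cylinders, so it is stable.
\qquad $\square$

\medskip
Let $\psi_j:\Sigma\to[0,1]$ be a $2/\rho(x_j)$-Lipschitz function
that equals 1 on $B(x_j,\rho(x_j)/4)$ and vanishes outside
$B(x_j,\rho(x_j))$. Set $\psi_0=\prod_{j\ge1}(1-\psi_j)$; this
function is supported in $Y$. The discs $B(x_j,\rho(x_j))$ have
bounded overlap, by a comparison of areas. Since
$\sum_{j\ge0}\psi_j\ge1$, the function
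$(\sum_{j\ge0}\psi_j^2)^{1/2}$ is bounded below by an absolute
constant. Divide all the $\psi_j$ by it. In case (ii), we also
split the function with index 0 into its restrictions to the thin
cylinders. We obtain Lipschitz functions $\chi_a$ with stable
supports such that $\sum\chi_a^2=1$. The sum $\sum|\nabla\chi_a|^2$
is at most $C\rho^{-2}$ and vanishes outside
$X^+\doteq\bigcup_j\overline B(x_j,\rho(x_j))$.

Let $0<r\le1$ be an absolute constant, to be fixed below. Take a
maximal collection $y_1,\ldots,y_n\in X^+$ such that the discs
$B(y_i,r\rho(y_i)/10)$ are disjoint. The open discs
$D_i=B(y_i,r\rho(y_i))$ cover $X^+$, and $n\le C\nu/r^2$. The
concentric discs $5D_i$ are embedded, and their overlap is bounded
independently of $r$. Let $\beta_i$ be the area measure on $D_i$,
normalized to have mass 1, and let $\|\cdot\|_i$ be the norm of
$L^2(\beta_i)$. There is an absolute constant $C_1$, independent of
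$r$, such that for any set $S$ of indices
$$
\int_{\Sigma\setminus\bigcup_{i\in S}D_i}u^2\sum_a|\nabla\chi_a|^2
\,dA\le C_1r^2\sum_{i\notin S}\|u\|_i^2. \eqno (6)
$$

Set $\mathcal H=\bigoplus_iL^2(\beta_i)$, and let
$J:H^1(\Sigma)\to\mathcal H$ be the compact operator of restriction
to the discs. Assume that $C_1r^2\le1$. By (2) and (6), the form
$Q(u)+\|Ju\|^2$ is positive for $u\ne0$. Being the form of a
Schr\"odinger operator with a bounded potential, it is coercive.
For $f\in\mathcal H$, let $Rf\in H^1(\Sigma)$ be the solution $u$
of
$$
Q(u,v)+\langle Ju,Jv\rangle=\langle f,Jv\rangle,\quad\forall\,v\in
H^1(\Sigma). \eqno (7)
$$
Taking for $v$ the negative part of $u$, we see that $f\ge0$
implies $Rf\ge0$.

The operator $K=JR$ on $\mathcal H$ is compact and self-adjoint. It
follows from (7) that $J$ maps $\ker Q$ isomorphically onto
$\ker(I-K)$. Moreover, $Q(Rf,Rf')=\langle f-Kf,Kf'\rangle$, so $K$
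has at most one eigenvalue greater than 1, counted with
multiplicity.

Let $e_i\in\mathcal H$ be the unit vector equal to 1 in the $i$th
summand and to 0 in the others. Let $f\ge0$ and $u=Rf$. Choose a
conformal coordinate $z$ in which $D_i$ is the unit disc; then
$\{|z|<4\}\subset5D_i$. In this coordinate $\beta_i$ is comparable
to the Lebesgue measure on $D_i$, and the density $b$ of
$\sum_j\beta_j$ is at most $C$. Since $\lambda u\ge0$, equation (7)
says that $-\Delta u+bu$ is not less than the density of the
measure $f_i\beta_i$. The Proposition of Appendix~A gives
$$
\inf_{D_i}u\ge c\,\|u\|_i,\qquad\inf_{D_i}u\ge c\,\langle
f,e_i\rangle. \eqno (8)
$$
Here $\inf$ is the essential infimum, and $c\in(0,1]$ is an
absolute constant. It depends neither on $r$ nor on the conformal
factor of $h$. We now fix $r$ so that $C_1r^2\le c^3/2$.

For $S\subset\{1,\ldots,n\}$, consider the deformed operator
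$$
K^S=K-c\sum_{i\notin S}e_i^*\otimes e_i.
$$
By the second inequality in (8), it preserves the cone of
nonnegative functions. Let $\Omega_S$ be the union of those
supports of the functions $\chi_a$ that meet
$\bigcup_{i\in S}D_i$.

\begin{lemma} If $\Omega_S$ is stable, then $\|K^S\|<1$.
\end{lemma}
{\bf Proof.} The operator $K^S$ is compact and self-adjoint, and
$|\langle K^Sf,f\rangle|\le\langle K^S|f|,|f|\rangle$. Suppose that
$\kappa=\|K^S\|\ge1$. Then $K^Sf=\kappa f$ for a nonzero $f\ge0$.
Set $u=Rf$. We have
$$
Ju=\kappa f+c\sum_{i\notin S}\langle f,e_i\rangle e_i.
$$
Hence $u\ne0$ and $Ju-f\ge0$. For $i\notin S$,
$$
\langle Ju-f,e_i\rangle=\frac{\kappa+c-1}{\kappa+c}\,\langle
Ju,e_i\rangle\ge\frac c2\inf_{D_i}u.
$$
Now (7) and (8) give
$$
Q(u)=-\langle Ju-f,Ju\rangle\le-\frac c2\sum_{i\notin
S}\Bigl(\inf_{D_i}u\Bigr)^2\le-\frac{c^3}2\sum_{i\notin
S}\|u\|_i^2.
$$

On the other hand, replace all the functions $\chi_a$ whose
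supports meet $\bigcup_{i\in S}D_i$ by a single function, the
square root of the sum of their squares. This function is supported
in $\Omega_S$, so all members of the new family have stable
supports. The sum of the squared gradients has not increased, and
it now vanishes on $\bigcup_{i\in S}D_i$. By (2) and (6),
$$
Q(u)>-C_1r^2\sum_{i\notin S}\|u\|_i^2.
$$
This contradicts the choice of $r$. \qquad $\square$

\medskip
In particular, $\|K^\emptyset\|<1$. So $P=I-K^\emptyset$ is
positive definite and invertible, and
$P^{-1}=\sum_{k\ge0}(K^\emptyset)^k$ preserves nonnegative
functions. Therefore
$$
M_{ij}=\delta_{ij}-c\,\langle P^{-1}e_i,e_j\rangle,\quad
i,j=1,\ldots,n,
$$
is a Schr\"odinger matrix. Note that
$I-K^S=P-c\sum_{i\in S}e_i^*\otimes e_i$, and that $K^S=K$ when $S$
is the set of all indices. Proposition~1 and Lemma~4 imply:
\begin{quote}
$\dim\ker M=m$, the matrix $M$ has at most one negative eigenvalue,
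and $M_S$ is positive definite whenever $\Omega_S$ is stable.
\end{quote}
In case (i) of Lemma~3 we get $m\le n\le C$, and we are done.

Consider case (ii), where $n\le C_2g$ with an absolute constant
$C_2\ge1$. Join two indices $i\ne j$ by an edge if
$\Omega_{\{i\}}\cap\Omega_{\{j\}}\ne\emptyset$. The degrees of this
graph are bounded by an absolute constant $d$. Indeed, the discs
$D_i$ and $B(x_j,\rho(x_j))$ lie near the thick part, have radii
between two absolute constants, and have bounded overlap. Each of
them meets at most one thin cylinder. Those that meet a given
cylinder lie within distance 1 of its boundary, whose length is at
most 3, so their number is bounded.

Set $\varepsilon=\min(\delta/C_2,1/2)$ and take $L$ from Theorem~1.
Suppose first that $\Omega_{S_0}$ is not stable for some connected
set $S_0$ of at most $2L$ indices. Let $S$ consist of the indices
that neither belong to $S_0$ nor have a neighbour in it. Then
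$\Omega_S\cap\Omega_{S_0}=\emptyset$, so $\Omega_S$ is stable by
Proposition~3. Hence $M_S$ is positive definite, and
$m\le|S^c|\le2L(d+1)$.

Otherwise, colour the indices with $t=(d+1)^{2L}$ colours so that
distinct indices at distance at most $2L$ in the graph get
different colours. Let $S$ be a set with at most $2L$ colours. Its
connected components have at most $2L$ elements, since a connected
set of $2L+1$ indices has $2L+1$ colours. So $\Omega_S$ is a
disjoint union of stable sets, and $M_S$ is positive definite.
Theorem~1 gives
$$
m\le\varepsilon n+n_0\le\delta g+n_0,
$$
where $n_0$ depends only on $\delta$. \qquad $\square$

\appendix

\section{The weak Harnack inequality}

\begin{proposition} Let $0\le b\le b_0$ and $F\ge0$ be functions on
the disc $|z|<4$ in the plane, with $F\in L^2$. Let $u\ge0$ belong
to $H^1$ and satisfy $-\Delta u+bu\ge F$ in the weak sense. Then
$$
\|u\|_{L^2(|z|<2)}+\int_{|z|<1}F\le C(b_0)\inf_{|z|<1}u.
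$$
\end{proposition}
{\bf Proof.} The bound for the first term is the weak Harnack
inequality for nonnegative supersolutions \cite[Theorem~8.18]{GT};
in dimension 2 it holds with the exponent 2. Let $\eta\ge0$ be a
fixed smooth function that is supported in $|z|<2$ and equals 1 on
$|z|<1$. Then $\int_{|z|<1}F\le\int u\,(-\Delta\eta+b\eta)$, and
the right-hand side is bounded by a multiple of the first term.
\qquad $\square$

\section{Thin cylinders}

The {\it thick part} of a closed orientable hyperbolic surface is
the set where $\mathrm{inj}\ge1/2$. Its complement is described by
the collar theorem.

The simple closed geodesics of length at most
$2\,\mathrm{arcsinh}\,1$ have disjoint embedded collars, and
$\mathrm{inj}>\mathrm{arcsinh}\,1$ outside these collars. In the
collar of a geodesic of length $\ell$, at the signed distance $s$
from the geodesic, we have
$$
\sinh(\mathrm{inj})=\sinh(\ell/2)\cosh s.
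$$
The circle at level $s$ has length $\ell\cosh s$.

It follows that the set $\{\mathrm{inj}<1/2\}$ is a finite disjoint
union of cylinders of the form $\{|s|<w\}$. These are the {\it thin
cylinders}. On a level circle in the closure of such a cylinder,
the injectivity radius is constant, and the length of the circle is
at most $2\sinh(\mathrm{inj})\le3\,\mathrm{inj}$. Since
$\mathrm{inj}$ is 1-Lipschitz, distinct thin cylinders are at
distance at least $2(\mathrm{arcsinh}\,1-1/2)>3/4$ from each other.

For the collar theorem in this form, see
\cite[Theorems 4.1.1 and 4.1.6]{Bu}.

\end{document}
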